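\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\p}{\partial}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mat}{Mat}

\title[Structure of colored HOMFLY-PT for arbitrary links]
{Algebraic structure of colored HOMFLY-PT polynomials for arbitrary links}
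\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every framed oriented link the correlation differentials of the Ooguri-Vafa partition function are meromorphic on a product of algebraic curves, with poles on divisors that do not depend on the genus. The curves and the divisors are given by explicit equations attached to a braid, and for a knot the curve maps to the augmentation variety. Consequently, the $n$-point coefficients in all genera are combinations of finitely many fixed sequences, with rational functions as coefficients.

For torus knots in the spectral framing two stronger properties are known: quasi-polynomiality and topological recursion. We prove that they do not extend to all knots. For a knot with nontrivial Alexander polynomial they fail in every framing except possibly one, and for the figure-eight knot they fail in every framing. This disproves the proposal of Gu, Jockers, Klemm, and Soroush for general knots.
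\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The colored HOMFLY-PT polynomials are the $\mathfrak{gl}_N$ quantum invariants of Witten and Reshetikhin-Turaev~\cite{Witten,RT}, regarded as functions of $q=e^{\hbar/2}$ and $A=q^N$. Ooguri and Vafa~\cite{OV} collected them into a partition function whose logarithm has a genus expansion. Its coefficients $C^{(g)}_{\mu_1\dots\mu_n}$ define formal power series and formal differentials
\[
F_{g,n}=\sum_{\mu_1,\dots,\mu_n\geq1}C^{(g)}_{\mu_1\dots\mu_n}X_1^{\mu_1}\cdots X_n^{\mu_n},
\qquad \omega_{g,n}=d_1\cdots d_nF_{g,n}.
\]

For torus knots these objects are well understood. Brini, Eynard, and Mari\~no~\cite{BEM} found a spectral curve for them, and the topological recursion~\cite{EO} on it was derived from a matrix model in~\cite{BEO}. Dunin-Barkowski, Popolitov, Shadrin, and Sleptsov~\cite{DPSS} proved combinatorially that in a particular framing, called spectral, and for $2g-2+n>0$,
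\begin{equation}\label{eq:QP}
C^{(g)}_{\mu_1\dots\mu_n}=\sum_{\eta\in\{1,2\}^n}P_{g,\eta}(\mu_1,\dots,\mu_n)\,\xi^{\eta_1}_{\mu_1}\cdots\xi^{\eta_n}_{\mu_n}.
\end{equation}
Here $P_{g,\eta}$ are polynomials and the sequences $\xi^1,\xi^2$ come from Jacobi polynomials. They proved this quasi-polynomiality for an extension of the partition function, where it says that $\omega_{g,n}$ is meromorphic on the curve and is a finite sum of products of certain differentials in one variable. Topological recursion for the extension was established in~\cite{DKPSS,BDKS}, and Hock and Shadrin~\cite{HS} recently transferred it to the augmentation curve. All these results rest on explicit formulas special to torus knots.

For other knots the picture has been largely conjectural. The function $F_{0,1}$ is expected to be described by the augmentation curve of knot contact homology~\cite{AV,AENV}. Gu, Jockers, Klemm, and Soroush~\cite{GJKS} proposed that topological recursion on this curve, with a kernel built from $\omega_{0,2}$, applies to any knot; the choice of the initial data is raised as a question in~\cite{HS2}. A recursive scheme based on holomorphic curves is described in~\cite{EN}. The $q$-holonomicity theorem of~\cite{GLL} gives an algebraic equation for $\exp(X\p_XF_{0,1})$. Webster and Zaimi~\cite{WZ} identified the classical limit of a skein module, introduced by Gaiotto, Kannagi, and Sanjurjo~\cite{GKS}, with abelianized knot contact homology in degree $0$. We know of no result that continues $\omega_{0,2}$, or any stable $\omega_{g,n}$, to a curve for a general knot.

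Our main result does this for all links, all integer framings and all $(g,n)$. For a knot we construct a compact curve $\Sigma$ over $\Q(A)$, a function $J$ on $\Sigma$, and a function $\tau$ on $\Sigma\times\Sigma$. We prove (Theorem~\ref{thm:main}) that for $(g,n)\neq(0,1)$
\[
X_1\frac{\p F_{g,n}}{\p X_1}=\sum\frac{P(z_1,\dots,z_n)}{d_1\cdots d_M},\qquad M\leq 6g-4+3n .
\]
The sum is finite, the numerators are regular on a fixed affine part of $\Sigma^n$, and each factor of a denominator is $J(z_i)$ or $\tau(z_i,z_j)$. For a link there is one curve for each component. The counterpart of~\eqref{eq:QP} is Theorem~\ref{thm:coeff}: there are finitely many sequences $\xi^\alpha$, independent of $g$, and polynomials $Q_g\neq0$, $P_{g,\alpha}$ with
\[
Q_g(\mu)\,C^{(g)}_{\mu_1\dots\mu_n}=\sum_\alpha P_{g,\alpha}(\mu)\,\xi^\alpha_{\mu_1\dots\mu_n}.
\]
We also prove that $\Sigma$ maps to the augmentation variety (Proposition~\ref{prop:aug}).

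One would like to remove the factors $\tau(z_i,z_j)$, that is, to have~\eqref{eq:QP} and topological recursion for every knot. Our second result (Theorem~\ref{thm:fail}) shows that this is impossible. If the Alexander polynomial is not $1$, then $\omega_{0,3}$ is a finite sum of products in at most one framing, and never in the zero framing. If the knot is in addition amphichiral, this happens in no framing. Thus the spectral framing in~\cite{DPSS} is the only possible one. For the figure-eight knot, no choice of a curve with finitely many ramification points, a kernel and a framing makes topological recursion work.

The proof of the main result uses the meson operators and the idea of open loop equations from~\cite{GKS}, see also~\cite{WZ}. In the classical limit these equations are among Ng's equations for knot contact homology~\cite{Ng}. We put the exact equations in a fixed point form and solve them to all orders in $\hbar$, uniformly over all parallel cables of the link. The proof of the second result combines the Melvin-Morton-Rozansky theorem~\cite{BNG} with a version of the $x$-$y$ swap formula for $\omega_{0,3}$, cf.~\cite{ABDKS}.

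\subsection{Structure of the paper}
In Section~\ref{sec:prelim} we fix the conventions. In Section~\ref{sec:mesons} we derive the Schwinger-Dyson equation, and in Section~\ref{sec:curve} we obtain the spectral curve from its classical limit. Section~\ref{sec:main} contains the main theorem and its consequence for the coefficients. In Section~\ref{sec:aug} we compare the curve with the augmentation variety. In Section~\ref{sec:three} we compute $F_{0,3}$ near $A=1$, and in Section~\ref{sec:fail} we deduce the failure of topological recursion.

\section{Skein preliminaries}\label{sec:prelim}

Put $q=e^{\hbar/2}$, $A=e^{t/2}$, $\kk=\Q(A)$, and $D_i=X_i\,\p/\p X_i$. We work in the braided monoidal category over $\Q(q,A)$ generated by an object $V$ whose braiding $c=c_{V,V}$ satisfies $c-c^{-1}=q-q^{-1}$, with direct summands added. Thus $\operatorname{End}(V^{\ot n})$ is the Hecke algebra with generators $\sigma_1,\dots,\sigma_{n-1}$. Closing the leftmost strand defines a partial trace $E$ with
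\begin{equation}\label{eq:E}
E\big((1\ot u)\,\varphi\,(1\ot v)\big)=uE(\varphi)v,\qquad
E(1)=\frac{A-A^{-1}}{q-q^{-1}},\qquad E(c^{\pm1}\ot1)=A^{\pm1}.
\end{equation}
Closing all strands gives the Markov trace $\tr$. It is cyclic, and $\tr\varphi=\tr E(\varphi)$.

Let $L$ be a framed oriented link with $\ell$ components, and let $H_{R_1,\dots,R_\ell}(L)$ be its unnormalized colored HOMFLY-PT invariant. For the unknot it is the Schur function $s_R(p^*)$, where $p^*_m=(A^m-A^{-m})/(q^m-q^{-m})$. Raising the framing of a component by one multiplies the invariant by $A^{|R|}e^{\hbar\kappa_R}$, where $\kappa_R$ is the sum of the contents of the boxes of $R$. Coloring two parallel copies of a component by $R$ and $R'$ is the same as coloring this component by the product $s_Rs_{R'}$~\cite{Lukac}.

The Ooguri-Vafa partition function $Z=\sum H_{R_1,\dots,R_\ell}(L)\prod_as_{R_a}(p^{(a)})$ has the standard genus expansion
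\begin{equation}\label{eq:genus}
\log Z=\sum_{g\geq0,\ n\geq1}\frac{\hbar^{2g-2+n}}{n!}\sum_{\ba,\mu}C^{(g),\ba}_{\mu_1\dots\mu_n}\,p^{(a_1)}_{\mu_1}\cdots p^{(a_n)}_{\mu_n},
\end{equation}
with symmetric coefficients in $\Q[A^{\pm1}]$; see e.g.~\cite{LP}. (A change of framing acts by the exponentiated cut-and-join operator, which preserves this form.) Here $\ba=(a_1,\dots,a_n)$ runs over all tuples of components.

\begin{definition}
The $n$-point functions and the wave function of $L$ are
\[
F^{\ba}_{g,n}=\sum_\mu C^{(g),\ba}_{\mu_1\dots\mu_n}X_1^{\mu_1}\cdots X_n^{\mu_n},\qquad
\Psi_L=\sum_{r_1,\dots,r_\ell\geq0}H_{(r_1),\dots,(r_\ell)}(L)\,X_1^{r_1}\cdots X_\ell^{r_\ell}.
\]
\end{definition}

Let $L_\ba$ be the $n$-component link whose $i$-th component is a parallel copy of the component $a_i$ of $L$. By the Cauchy identity and the product rule above, $\Psi_{L_\ba}$ is the value of $Z$ at $p^{(a)}_m=\sum_{i:\,a_i=a}X_i^m$. Hence
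\begin{equation}\label{eq:miwa}
\log\Psi_{L_\ba}=\sum_{h\geq0,\ l\geq1}\frac{\hbar^{2h-2+l}}{l!}\sum_{i_1,\dots,i_l=1}^nF_{h,l}^{(a_{i_1},\dots,a_{i_l})}(X_{i_1},\dots,X_{i_l}).
\end{equation}

\section{The meson operators and the Schwinger-Dyson equation}\label{sec:mesons}

\subsection{Merging and splitting}
Let $e_r\in\operatorname{End}(V^{\ot r})$ be the symmetrizer, so that $\sigma_ie_r=e_r\sigma_i=qe_r$. Let $S_r$ be its image and $S=\bigoplus_{r\geq0}S_r$. Let $\nu$ act on $S_r$ by $q^{2r}$, and define
\[
m=e_{r+1}\colon V\ot S_r\to S_{r+1},\qquad m^*=(q^{2r+2}-1)e_{r+1}\colon S_{r+1}\to V\ot S_r .
\]

\begin{lemma}\label{lem:one}
We have $mm^*=\nu-1$, $\ m(1\ot m)(c\ot1)=q\,m(1\ot m)$, and
\[
m^*m=q^2-1+q\,(1\ot m)(c\ot1)(1\ot m^*)=q^2c_{S,V}c_{V,S}-1 .
\]
\end{lemma}

\begin{proof}
The first two identities are immediate. Put $e=1\ot e_r$ and $[r]=(q^r-q^{-r})/(q-q^{-1})$. The third identity is the usual recursion $[r+1]e_{r+1}=q^{-r}e+[r]\,e\sigma_1e$. For the last one, write the monodromy as
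\[
\sigma_1\cdots\sigma_r\sigma_r\cdots\sigma_1=1+(q-q^{-1})\sum_{j=1}^r\sigma_j\cdots\sigma_2\sigma_1\sigma_2\cdots\sigma_j .
\]
Multiplication by $e$ on both sides turns this into $e+q^{-1}(q^{2r}-1)\,e\sigma_1e$.
\end{proof}

Now consider $S^{\ot k}$. Let $m_i\colon V\ot S^{\ot k}\to S^{\ot k}$ be the braiding $c_{V,S^{\ot(i-1)}}$ followed by $m$ on the $i$-th factor. Let $m_i^*$ be $m^*$ on the $i$-th factor followed by $c^{-1}_{V,S^{\ot(i-1)}}$. Let $\nu_i$ be $\nu$ on the $i$-th factor, and let $T_i$ be $c_{S,S}$ on the factors $i,i+1$. The \emph{meson operators} are
\[
\gamma_{ij}=m_im_j^*\in\operatorname{End}(S^{\ot k}),\qquad \gamma_{ii}=\nu_i-1 .
\]
By Lemma~\ref{lem:one}, $L_i=q^{-2}(1+m_i^*m_i)$ is the monodromy of $V$ around the $i$-th factor. Its inverse is $q^2(1-m_i^*\nu_i^{-1}m_i)$.

\begin{lemma}\label{lem:rel}
Let $c_{jl}$ be $c$, $qc$, $c^{-1}$ for $j<l$, $j=l$, $j>l$, respectively. Then
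\begin{align}
m_j^*m_l&=(q^2-1)\delta_{jl}+(1\ot m_l)(c_{jl}\ot1)(1\ot m_j^*),\label{eq:R1}\\
m_i(1\ot m_l)(c\ot1)&=q^{\delta_{il}}\,m_l(1\ot m_i),\qquad i\leq l,\label{eq:R2}\\
T_im_i&=m_{i+1}(1\ot T_i),\qquad T_im_{i+1}=m_iL_{i+1}(1\ot T_i),\label{eq:R3}\\
(1\ot T_i)m_i^*&=m_{i+1}^*T_i,\qquad (1\ot T_i)m_{i+1}^*=L_{i+1}^{-1}m_i^*T_i .\label{eq:R4}
\end{align}
For $j\neq i,i+1$ the operators $m_j$ and $m_j^*$ intertwine $T_i$ and $1\ot T_i$.
\end{lemma}

\begin{proof}
For equal indices, \eqref{eq:R1} and~\eqref{eq:R2} follow from Lemma~\ref{lem:one}. Everything else is naturality of the braiding. The strands $V$ pass over the factors that are not involved, so we may take $k=2$. Then
\begin{align*}
m_1^*m_2&=(1\ot1\ot m)(c_{V,V\ot S}\ot1)(1\ot m^*\ot1)=(1\ot m_2)(c\ot1)(1\ot m_1^*),\\
m_2^*m_1&=(1\ot m\ot1)(c^{-1}_{V,V\ot S}\ot1)(1\ot1\ot m^*)=(1\ot m_1)(c^{-1}\ot1)(1\ot m_2^*),\\
m_2(1\ot m_1)&=(m\ot m)(c_{V,V\ot S}\ot1)=m_1(1\ot m_2)(c\ot1).
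\end{align*}
Next, $T_1m_1=(1\ot m)c_{V\ot S,S}=m_2(1\ot T_1)$ and $m_2^*T_1=(1\ot T_1)m_1^*$, whence $(1\ot T_1)L_1=L_2(1\ot T_1)$. Finally,
\begin{align*}
T_1m_2&=(m\ot1)c_{S,V\ot S}(c_{V,S}\ot1)=m_1(1\ot T_1)L_1,\\
m_1^*T_1&=c_{S,V\ot S}(1\ot m^*)=(1\ot T_1)L_1m_2^*.\qedhere
\end{align*}
\end{proof}

Let $\fF$ be the free algebra over $\Q[q^{\pm1},A^{\pm1}]$ on the symbols $\gamma_{ij}$, $i\neq j$, and the invertible symbols $\nu_i$, with $\gamma_{ii}:=\nu_i-1$. It acts on $S^{\ot k}$.

\begin{lemma}\label{lem:rho}
There is an algebra homomorphism $\rho\colon\fF\to\Mat_k(\fF)$ such that
\[
w\,m_l=\sum_pm_p\big(1\ot\rho(w)_{pl}\big),\qquad \rho(w)\equiv w\cdot\mathrm{Id}\pmod{q-1}.
\]
\end{lemma}

\begin{proof}
It is enough to treat the generators. We have $\nu_i^{\pm1}m_l=q^{\pm2\delta_{il}}m_l(1\ot\nu_i^{\pm1})$. By~\eqref{eq:R2} and the Hecke relation,
\[
m_i(1\ot m_l)(c_{jl}\ot1)=\alpha\,m_l(1\ot m_i)+\alpha'm_i(1\ot m_l)
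\]
for Laurent polynomials $\alpha,\alpha'$ in $q$ with $\alpha(1)=1$, $\alpha'(1)=0$. So~\eqref{eq:R1} gives
$\gamma_{ij}m_l=(q^2-1)\delta_{jl}m_i+\alpha\,m_l(1\ot\gamma_{ij})+\alpha'm_i(1\ot\gamma_{lj})$.
\end{proof}

From~\eqref{eq:E} and~\eqref{eq:R1} we also get
\begin{equation}\label{eq:hat}
\hat\gamma_{lj}:=E(m_j^*m_l)=
\begin{cases}
A^{-1}\gamma_{lj},&l<j,\\
q(A\nu_j-A^{-1}),&l=j,\\
A\gamma_{lj},&l>j.
\end{cases}
\end{equation}

\subsection{The Schwinger-Dyson equation}
Every framed oriented link $L$ is the closure of a braid $\beta$ with the blackboard framing. Let $\beta$ have $k$ strands and permutation $\pi$, and let $T$ be its action on $S^{\ot k}$. We identify the components of $L$ with the cycles of $\pi$.

Conjugation by $1\ot T_i$ acts on $L_1,\dots,L_k$ as the Artin automorphism $L_i\mapsto L_{i+1}$, $L_{i+1}\mapsto L_{i+1}^{-1}L_iL_{i+1}$. By induction on the length of $\beta$, Equations~\eqref{eq:R3} and~\eqref{eq:R4} give elements $W_i$ of the free group on the letters $L_j$ such that
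\begin{equation}\label{eq:W}
Tm_i=m_{\pi(i)}W_i\,(1\ot T),\qquad (1\ot T)m_i^*=W_i^{-1}m^*_{\pi(i)}T .
\end{equation}
The same induction shows that deleting strands from $\beta$ amounts to deleting the corresponding letters from the words of the remaining strands.

Let $M_j\in GL_k(\fF)$ have the entries $(M_j)_{lp}=\delta_{lp}+\gamma_{lj}\delta_{jp}$. Its inverse has the entries $\delta_{lp}-\gamma_{lj}\nu_j^{-1}\delta_{jp}$. Since $m_lL_j=q^{-2}\sum_p(M_j)_{lp}m_p$, we obtain
\begin{equation}\label{eq:Phi}
Tm_i=\sum_l\Phi_{il}\,m_l(1\ot T),\qquad \Phi_{il}:=W_i(q^{-2}M_1,\dots,q^{-2}M_k)_{\pi(i),l}.
\end{equation}

Let $\hat x$ act on $S_{r_1}\ot\dots\ot S_{r_k}$ by $x_1^{r_1}\cdots x_k^{r_k}$, and put $X_a=\prod_{i\in a}x_i$ for each cycle $a$. Then $\Psi_L=\tr(T\hat x)$. For $w\in\fF$ define
\[
\av{w}=\tr(wT\hat x)/\Psi_L\in\Q(q,A)[[x_1,\dots,x_k]],
\]
and extend this functional linearly over series in $x$.

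\begin{proposition}\label{prop:SD}
Put $G_{ij}=x_i\sum_{l,n}\hat\gamma_{nj}\,\rho(\Phi_{il})_{nl}$. For all $w\in\fF$ we have
\begin{equation}\label{eq:SD}
\av{w\gamma_{ij}}=\sum_p\av{\rho(w)_{pi}\,G_{pj}} .
\end{equation}
\end{proposition}

\begin{proof}
We move $m_i$ once around the trace. By Lemma~\ref{lem:rho} and cyclicity,
\[
\tr(w\,m_im_j^*T\hat x)=\sum_p\tr\big((1\ot\rho(w)_{pi})\,m_j^*\,T\hat x\,m_p\big).
\]
By~\eqref{eq:Phi} and Lemma~\ref{lem:rho},
$T\hat x\,m_p=x_p\sum_{l,n}m_n\big(1\ot\rho(\Phi_{pl})_{nl}T\hat x\big)$.
It remains to apply $E$ and~\eqref{eq:hat}.
\end{proof}

\begin{corollary}\label{cor:int}
We have $\av{\fF}\subset\Q[q^{\pm1},A^{\pm1}][[x]]\subset\kk[[x,\hbar]]$.
\end{corollary}

\begin{proof}
Since $\nu_i^{-1}=1-\nu_i^{-1}\gamma_{ii}$, each element of $\fF$ is a constant plus a sum of terms $w\gamma_{ij}$. We have $\av{1}=1$, and each $G_{pj}$ is divisible by $x_p$. So the claim follows from~\eqref{eq:SD} by induction on the degree in $x$.
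\end{proof}

\section{The spectral curve}\label{sec:curve}

Set $q=1$ and let the variables $\gamma_{ij}$ commute. With $x=\diag(x_1,\dots,x_k)$, the equations $\gamma_{ij}=G_{ij}$ take the form
\begin{equation}\label{eq:cl}
\gamma=x\,\Phi(\gamma)\,\hat\gamma .
\end{equation}
The right hand side vanishes at $x=0$. Hence~\eqref{eq:cl} has a unique solution $\bar\gamma\in\Mat_k(\kk[[x]])$ vanishing at $x=0$. Put $\bar\nu_i=1+\bar\gamma_{ii}$. The Jacobian
\[
\mathbf J=\big(\delta_{\alpha\alpha'}-\p G_\alpha/\p\gamma_{\alpha'}\big)\big|_{\gamma=\bar\gamma}
\]
is a $k^2\times k^2$ matrix, equal to the identity at $x=0$. We say that an index $\alpha=(i,j)$ has \emph{type} $(a,b)$ if $i$ lies in the cycle $a$ and $j$ lies in the cycle $b$. It is \emph{mixed} if $a\neq b$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The mixed entries of $\bar\gamma$ vanish. The entries of type $(a,a)$ form the solution for the sub-braid on the cycle $a$.
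\item The matrix $\mathbf J$ is block diagonal with respect to the types. The block of type $(a,b)$ is the same as for the sub-braid on $a\cup b$.
\item Each entry of $\bar\gamma$ of type $(a,a)$ is a monomial in $x$ times a series in $X_a$. The determinant of the block of $\mathbf J$ of type $(a,b)$ is a series in $X_a,X_b$ with constant term $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a sign and factors $\nu^{-1}_{j_r}$, each term of $G_{ij}$ has the form
\[
x_i\,\gamma_{\pi(i)j_1}\gamma_{j_1j_2}\cdots\gamma_{j_{s-1}j_s}\hat\gamma_{j_sj},
\]
where $j_1,\dots,j_s$ are the indices of a subword of $W_i$ (for $s=0$ the term is $x_i\hat\gamma_{\pi(i)j}$). Every change of the cycle along the path $\pi(i),j_1,\dots,j_s,j$ contributes a mixed variable.

Work modulo products of two mixed variables. If $(i,j)$ has type $(a,a)$, only the paths inside $a$ survive. If it has type $(a,b)$ with $a\neq b$, only the paths that go once from $a$ to $b$ survive, and they give terms linear in the variables of type $(a,b)$. In both cases these are exactly the terms that survive for the corresponding sub-braid. Together with the uniqueness of $\bar\gamma$, this proves (1) and (2).

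Let $\mathbf e_i$ be the standard basis of $\mathbb Z^k$. Give $\gamma_{ij}$ the weight $\mathbf e_i-\mathbf e_j$ and $x_i$ the weight $\mathbf e_i-\mathbf e_{\pi(i)}$. The system~\eqref{eq:cl} is homogeneous, so $\bar\gamma_{ij}$ has weight $\mathbf e_i-\mathbf e_j$, and the determinants of the blocks have weight $0$. The monomials in $x$ of a given weight, if there are any, are the multiples of one monomial by the monomials in the variables $X_a$. This proves (3).
\end{proof}

Mark one strand in each cycle. By part (3) we may specialize $x_i=X_a$ for the marked strand of $a$, and $x_i=1$ for the other strands.

\begin{definition}
After this specialization, let $B_a\subset\kk[[X_a]]$ be the $\kk$-algebra generated by $X_a$ and all $\bar\gamma_{ij}$, $\bar\nu_i^{-1}$ with $i,j\in a$. Put $Y_a=\bar\nu_i$ for the marked strand $i$, and let $J_a\in B_a$ be the determinant of the block of type $(a,a)$. For any two components $a,b$, possibly equal, let $\tau_{ab}\in B_a\ot B_b$ be the product of the determinants of the two mixed blocks for the link $L_{(a,b)}$.
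\end{definition}

Here and below $L_\ba$ is presented by the corresponding cable of $\beta$. The copies of each component are numbered from left to right, and the copies of marked strands are marked.

Since $J_a\neq0$, every derivation of $\operatorname{Frac}B_a$ over $\kk(X_a)$ vanishes. So this field is a finite extension of $\kk(X_a)$. Differentiating~\eqref{eq:cl} we also get
\begin{equation}\label{eq:DB}
X_a\frac{d}{dX_a}B_a\subset J_a^{-1}B_a .
\end{equation}

\begin{definition}
The \emph{spectral curve} $\Sigma_a$ is the smooth projective curve over $\kk$ with the function field $\operatorname{Frac}B_a$.
\end{definition}

The embedding $B_a\subset\kk[[X_a]]$ gives a $\kk$-point of $\Sigma_a$ at which $X_a$ is a local coordinate. All expansions are taken at this point. For example, for $\beta=\sigma_1$ the system~\eqref{eq:cl} reduces to $Y-1=AXY(AY-A^{-1})$, the curve of the unknot with framing $1$.

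\section{Algebraicity of connected correlators}\label{sec:main}

For a tuple $\ba=(a_1,\dots,a_n)$ let $\cO_\ba^{(M)}\subset\kk[[X_1,\dots,X_n]]$ be the span of the fractions whose numerator lies in $B_{a_1}\ot\dots\ot B_{a_n}$ and whose denominator is a product of at most $M$ factors of the form
\[
J_{a_i}(X_i),\qquad \tau_{a_ia_j}(X_i,X_j),\qquad 1\leq i,j\leq n .
\]
All these factors have constant term $1$. By~\eqref{eq:DB}, $D_i\cO_\ba^{(M)}\subset\cO_\ba^{(M+2)}$. Our goal is the following theorem.

\begin{theorem}\label{thm:main}
Let $L$ be any framed oriented link. Then $D_1F^{(a)}_{0,1}=\log Y_a$, and for all $(g,n)\neq(0,1)$, all $\ba$ and all $i$ we have
\[
D_iF^\ba_{g,n}\in\cO_\ba^{(6g-4+3n)} .
\]
In particular, $\omega^\ba_{g,n}=d_1\cdots d_nF^\ba_{g,n}$ is the expansion of a meromorphic $n$-differential on $\Sigma_{a_1}\times\dots\times\Sigma_{a_n}$. Its poles lie on the divisors $\tau_{a_ia_j}(z_i,z_j)=0$, $i\neq j$, and on the divisors where some $z_i$ belongs to a finite subset of $\Sigma_{a_i}$ independent of $g$ and $n$.
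\end{theorem}

We first solve the Schwinger-Dyson equation for an arbitrary braid, without specializing $x$. Let $B\subset\kk[[x]]$ be generated over $\kk$ by all $x_i$, $\bar\gamma_{ij}$, $\bar\nu_i^{-1}$. Let $\cO^{(M)}$ be the span of the fractions with numerator in $B$ whose denominator is a product of at most $M$ determinants of blocks of $\mathbf J$. The entries of $\mathbf J^{-1}$ lie in $\cO^{(1)}$.

\begin{proposition}\label{prop:solve}
For $w\in\fF$ we have $\av w=w(\bar\gamma)+\sum_{j\geq1}\hbar^jw_j$ with $w_j\in\cO^{(3j-1)}$. Here $w(\bar\gamma)\in B[[\hbar]]$ is the result of the substitution $\gamma=\bar\gamma$.
\end{proposition}

\begin{proof}
Let $\cP$ be obtained from $\fF$ by extending the scalars to $B[[\hbar]]$, and extend $\rho$ and $\av{\,\cdot\,}$ linearly. By Corollary~\ref{cor:int}, $\av{\cP}\subset\kk[[x,\hbar]]$. Let $I\subset\cP$ be the kernel of the substitution $\gamma=\bar\gamma$, and put $I^d=\cP$ for $d\leq0$. The elements $\epsilon_\alpha=\gamma_\alpha-\bar\gamma_\alpha$ generate $I$ as a left ideal. It suffices to prove the claim for the elements of $I$.

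For $\alpha=(i,j)$, Equation~\eqref{eq:cl} and the definition of $\mathbf J$ give
\[
G_\alpha-\bar\gamma_\alpha-\sum_{\alpha'}(\delta_{\alpha\alpha'}-\mathbf J_{\alpha\alpha'})\epsilon_{\alpha'}\in x_i\,(I^2+\hbar\cP).
\]
Let $d\geq1$ and $w\in I^{d-1}$. Since $\rho$ is multiplicative and $\rho(u)\equiv u\cdot\mathrm{Id}$ modulo $\hbar$, the entries of $\rho(w)-w\cdot\mathrm{Id}$ lie in $\sum_{s\geq1}\hbar^sI^{d-1-s}$. Subtracting $\bar\gamma_\alpha\av w$ from~\eqref{eq:SD}, we obtain
\begin{equation}\label{eq:step}
\sum_{\alpha'}\mathbf J_{\alpha\alpha'}\av{w\epsilon_{\alpha'}}\in\sum_px_p\Big\langle I^{d+1}+\sum_{s\geq1}\hbar^sI^{d-1-s}\Big\rangle .
\end{equation}

Define a filtration by $\cP_e=\sum\hbar^sI^d$, where the sum runs over $s,d\geq0$ with $3s+d\geq e$. An element $u\in\cP_e$ is the sum of a scalar $u_0\in\hbar^{\lceil e/3\rceil}B[[\hbar]]$ and of terms $\hbar^sw\epsilon_\alpha$ with $d\geq1$, $w\in I^{d-1}$, $3s+d\geq e$. The space inside the brackets in~\eqref{eq:step} is contained in $\cP_{d+1}$. Multiplying~\eqref{eq:step} by $\mathbf J^{-1}$, we therefore get a finite sum
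\[
\av u=u_0+\sum_\iota b_\iota\av{u_\iota},\qquad b_\iota\in\sum_px_p\cO^{(1)},\qquad u_\iota\in\cP_{e+1}.
\]

Start with $u\in I\subset\cP_1$ and iterate. The scalars that appear after $M$ steps have coefficients in $\cO^{(M)}$ and are divisible by $\hbar^{\lceil(M+1)/3\rceil}$. So they contribute to $\hbar^j$ only if $M\leq3j-1$. The remainder after $M$ steps lies in $(x_1,\dots,x_k)^M\kk[[x,\hbar]]$, hence tends to zero.
\end{proof}

\begin{proposition}\label{prop:wave}
We have $\hbar D_i\log\Psi_{L_\ba}=\log Y_{a_i}(X_i)+\sum_{j\geq1}\hbar^jv_j$ with $v_j\in\cO_\ba^{(3j-1)}$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:solve} to the cabled braid and specialize $x$. By Lemma~\ref{lem:local}, the solution and the blocks of the Jacobian are those of the sub-braids with one or two components. So $\cO^{(M)}$ is mapped into $\cO_\ba^{(M)}$.

Let $p$ be the marked strand of the $i$-th component. Inserting $\nu_p$ into the trace replaces $X_i$ by $e^\hbar X_i$. Hence $\log\av{\nu_p}=(e^{\hbar D_i}-1)\log\Psi_{L_\ba}$, and
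\[
\hbar D_i\log\Psi_{L_\ba}=\frac{\hbar D_i}{e^{\hbar D_i}-1}\log\av{\nu_p}.
\]
By Proposition~\ref{prop:solve}, $\log\av{\nu_p}$ has the asserted form, because $Y_{a_i}^{-1}\in B_{a_i}$. This form is preserved by the operator on the right: $D_i\log Y_{a_i}\in\cO_\ba^{(1)}$, and each factor $\hbar D_i$ adds at most two denominators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The formula for $F_{0,1}$ is the leading order of Proposition~\ref{prop:wave}. For the rest we may take $i=1$, by symmetry. Fix $\chi=2g-2+n\geq0$ and argue by induction on $g$. Consider the coefficient of $\hbar^\chi$ in
\[
\sum_{1\in\mathcal I\subset\{1,\dots,n\}}(-1)^{n-|\mathcal I|}D_1\log\Psi_{L_{\ba|_{\mathcal I}}}(X_{\mathcal I}).
\]
By Proposition~\ref{prop:wave} it lies in $\cO_\ba^{(3\chi+2)}$, and $3\chi+2=6g-4+3n$.

On the other hand, the alternating sum keeps exactly those terms of~\eqref{eq:miwa} in which each of the indices $1,\dots,n$ occurs. So this coefficient equals $D_1F^\ba_{g,n}$ plus a linear combination of first derivatives of the functions $F_{h,l}$ with $h<g$ and $2h-2+l=\chi$, evaluated at repeated arguments. Identifying variables attached to the same component maps the allowed numerators and denominators to allowed ones. So the additional terms lie in $\cO_\ba^{(3\chi+2)}$ by induction.
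\end{proof}

The proof computes each $\omega^\ba_{g,n}$ from the braid in finitely many steps. We now state the consequence for the coefficients.

\begin{theorem}\label{thm:coeff}
For every $L$ and $\ba$ there are finitely many algebraic power series $\xi^\alpha=\sum_\mu\xi^\alpha_\mu X^\mu$ in $n$ variables with the following property. For every $g$ with $(g,n)\neq(0,1)$ there are polynomials $Q_g\neq0$ and $P_{g,\alpha}$ in $\kk[\mu_1,\dots,\mu_n]$ such that
\[
Q_g(\mu)\,C^{(g),\ba}_\mu=\sum_\alpha P_{g,\alpha}(\mu)\,\xi^\alpha_\mu\qquad\text{for all }\mu .
\]
\end{theorem}

\begin{proof}
We use Bernstein's counting argument. The algebra $\mathcal R=\bigcup_M\cO_\ba^{(M)}$ is finitely generated, has dimension $n$, and is stable under the $D_i$. Let $\mathcal R_e$ be spanned by the products of at most $e$ generators. Then $\dim\mathcal R_e=O(e^n)$, and $D_i\mathcal R_e\subset\mathcal R_{e+e_0}$ for a constant $e_0$.

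If $\xi^1,\dots,\xi^r\in\mathcal R_{e_1}$ are independent over $\kk[D_1,\dots,D_n]$, then $r\binom{e+n}{n}\leq\dim\mathcal R_{e_1+ee_0}$ for all $e$. Letting $e\to\infty$ bounds $r$ independently of the $\xi^\alpha$. Take a maximal independent family. Then $D_1F^\ba_{g,n}\in\mathcal R$ depends on it over $\kk[D_1,\dots,D_n]$, and we take the coefficient of $X^\mu$ in the relation.
\end{proof}

\section{The augmentation variety}\label{sec:aug}

We recall the equations of the augmentation variety of a knot~\cite[Sections 3 and 5]{Ng}. The braid group on $k$ strands acts on polynomials in variables $a_{ij}$, $i\neq j$. The generator $\sigma_l$ acts, for $i\neq l,l+1$, by
\begin{gather*}
a_{li}\mapsto a_{l+1,i}-a_{l+1,l}a_{li},\quad a_{l+1,i}\mapsto a_{li},\quad a_{l,l+1}\mapsto-a_{l+1,l},\\
a_{il}\mapsto a_{i,l+1}-a_{il}a_{l,l+1},\quad a_{i,l+1}\mapsto a_{il},\quad a_{l+1,l}\mapsto-a_{l,l+1},
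\end{gather*}
and fixes the other variables. After adding an idle index $*$, a braid acts by $a_{i*}\mapsto\sum_j\Phi^L_{ij}a_{j*}$ and $a_{*i}\mapsto\sum_ja_{*j}\Phi^R_{ji}$.

Let $\mathbf A$ have the entries $a_{ij}$, $1-\mu$, $-\mu a_{ij}$ above, on, and below the diagonal, respectively. Let $\hat{\mathbf A}$ have the entries $Ua_{ij}$, $U-\mu$, $-\mu a_{ij}$. For a braid of writhe $\mathrm w$ put $\Lambda=\diag(\lambda\mu^{\mathrm w}U^{-(\mathrm w-k+1)/2},1,\dots,1)$. A point $(\lambda,\mu,U)$ lies in the augmentation variety of the closure if the following equations for the $a_{ij}$ have a solution:
\begin{equation}\label{eq:Ng}
\hat{\mathbf A}=\Lambda\Phi^L\mathbf A,\qquad \mathbf A=\hat{\mathbf A}\Phi^R\Lambda^{-1}.
\end{equation}

\begin{proposition}\label{prop:aug}
For a knot with framing $f$, the formula
\[
(\lambda,\mu,U)=(A^{1-f}X^{-1}Y^{-f},\,Y^{-1},\,A^2)
\]
defines a nonconstant rational map from $\Sigma$ to the augmentation variety of the mirror knot.
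\end{proposition}

\begin{proof}
By~\eqref{eq:W}, $(1\ot T)m_j^*=\sum_pm_p^*\Phi'_{pj}T$ for a matrix $\Phi'$ over $\fF$. Hence $T\gamma_{ij}T^{-1}=(\Phi\gamma\Phi')_{ij}$, and cyclicity of the trace gives $x_j\av{\gamma_{ij}}=x_i\av{(\Phi\gamma\Phi')_{ij}}$. By Proposition~\ref{prop:solve}, at $\hbar=0$ this becomes $\bar\gamma=x\Phi\bar\gamma\Phi'x^{-1}$. The matrix $\Phi(\bar\gamma)$ is invertible, being a permutation matrix at $x=0$. Comparing with~\eqref{eq:cl}, we find that at $\gamma=\bar\gamma$
\begin{equation}\label{eq:two}
\hat\gamma=\gamma\Phi'x^{-1},\qquad\gamma=x\Phi\hat\gamma .
\end{equation}
All $\av{\nu_i}$ are equal to $\Psi(e^\hbar X)/\Psi(X)$, so all $\bar\nu_i$ are equal to $Y$.

Put $a_{jl}=Y^{-1}\gamma_{lj}$ for $j<l$ and $a_{jl}=-\gamma_{lj}$ for $j>l$. Then $\mathbf A=Y^{-1}\gamma^{\top}$ and $\hat{\mathbf A}=AY^{-1}\hat\gamma^{\top}$. At $q=1$, Equations~\eqref{eq:R3} and~\eqref{eq:R4} show that $T_l$ acts by
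\[
m_l\mapsto m_{l+1},\quad m_{l+1}\mapsto m_l-a_{l+1,l}m_{l+1},\quad
m_l^*\mapsto m^*_{l+1},\quad m^*_{l+1}\mapsto m_l^*-a_{l,l+1}m^*_{l+1}.
\]
With $a_{*i}=m_i$ and $a_{i*}=m_i^*$, this and the induced action on $\gamma_{ij}=m_im_j^*$ are the action of $\sigma_l^{-1}$ above. So for the mirror braid, which has writhe $-f$, we have $\Phi^R=\Phi^\top$ and $\Phi^L=\Phi'^\top$.

Now specialize $x_1=A^{1-k}X$ and $x_2=\dots=x_k=A$, as Lemma~\ref{lem:local}(3) allows. The transposes of~\eqref{eq:two} become~\eqref{eq:Ng} with $\Lambda=Ax^{-1}$. This gives the stated value of $\lambda$, which has a pole at $X=0$.
\end{proof}

\section{The three-point function near $A=1$}\label{sec:three}

From now on $K$ is a knot with zero framing, and $\Delta$ is its Alexander polynomial, normalized by $\Delta(Y)=\Delta(Y^{-1})$ and $\Delta(1)=1$. For $f\in\C$ put
\[
H^f_R=e^{f\hbar\kappa_R}H_R(K),\qquad Z^f=\sum_RH_R^f\,s_R(p).
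\]
The expansion~\eqref{eq:genus} still holds, by polynomiality in $f$, and defines $F^f_{g,n}$. Up to a rescaling of $X$, an integer $f$ gives the knot with framing $f$, and the unknot with $f=P/Q$ gives the extended partition function of~\cite{DPSS}.

We call a function of three variables \emph{one-body} (respectively, \emph{two-body}) if it is a sum of functions that depend on at most one (respectively, two) of them.

\begin{lemma}\label{lem:V}
There is a series $\cV\in\C[[y_1,y_2,y_3,t,\hbar]]$, symmetric in the $y_i$, such that
\[
H^f_R=\exp\big(\hbar^{-1}\cV(\hbar l_1,\hbar l_2,\hbar l_3)\big)\,s_R(p^*),\qquad l_i=R_i+3-i,
\]
for all $R$ with at most three rows. It has the form
\[
\cV=\sum_i\phi(y_i)+\hbar\cV_1+\hbar^2\cV_2+\cdots,\qquad
\cV_1=\sum_{i<j}\phi_2(y_i,y_j)+\text{one-body},
\]
where the coefficients are series in $t$. Up to one-body terms $\cV_2$ does not depend on $f$, and
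\begin{equation}\label{eq:MMR}
\phi=\tfrac12fy^2-t\log\Delta(e^y)+O(t^2),\qquad \phi_2=-\log\Delta(e^{y_1-y_2})+O(t).
\end{equation}
\end{lemma}

\begin{proof}
We have $\kappa_R=\frac12\sum_i(l_i-\frac52)^2+\mathrm{const}$. So the framing adds $fy^2/2$ to $\phi$ and one-body terms to the higher orders, and we may assume $f=0$.

Let $t=N\hbar$ with an integer $N\geq3$. We use three standard facts, see~\cite{CDM,BGRT}.
\begin{itemize}
\item The ratio $H_R(K)/s_R(p^*)$ is the value of the $\mathfrak{gl}_N$ weight system, in the representation $R$, on the Kontsevich integral of $K$ divided by that of the unknot. This quotient is the exponential of a series of symmetrized connected unitrivalent diagrams.
\item By the Duflo isomorphism, a symmetrized diagram acts on $R$ by the value at $R+\varrho$ of the invariant polynomial of the diagram obtained by inverse wheeling. Here $\varrho$ is the Weyl vector. Inverse wheeling is independent of $N$ and preserves degree and connectedness.
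\item The invariant polynomial of a diagram is a signed sum, over its ribbon structures, of products over the faces. A face with $j$ legs contributes the power sum $\mathsf p_j$, where $\mathsf p_0=N$.
\end{itemize}
A connected ribbon graph of degree $d$ and genus $h$ with $u$ legs has $2-2h+d-u$ faces. Its contribution to $\hbar^2\log(H_R(K)/s_R(p^*))$ is therefore a constant multiple of $\hbar^{2h}\prod_{\text{faces}}\hbar^{j+1}\mathsf p_j(R+\varrho)$. With $y_i=\hbar l_i$,
\[
\hbar^{j+1}\mathsf p_j(R+\varrho)=u_j(t,\hbar)+\hbar\sum_{i=1}^3\Big(y_i+\frac{t-5\hbar}2\Big)^j,
\]
where $u_j$ is a homogeneous polynomial of degree $j+1$. Thus $\hbar^2\log(H_R(K)/s_R(p^*))$ is a power series in $y,t,\hbar$, independent of $N$, and its terms involving $j$ of the variables $y_i$ are divisible by $\hbar^j$. Its term of order $\hbar^0$ depends only on $t$, and it vanishes because $H_\emptyset=1$. This gives the form of $\cV$. The identity holds for all $t$, since it holds for all $t=N\hbar$ with $N\geq3$.

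Finally, we use the Melvin-Morton-Rozansky theorem for $\mathfrak{sl}_N$~\cite{BNG}. It says that, for fixed $N$, the coefficient of $\hbar^d$ in $H_R(K)/s_R(p^*)$ is a polynomial of degree at most $d$ in the $R_i$, and that the terms of degree exactly $d$ add up to $\prod_{i<j\leq N}\Delta(e^{\hbar(R_i-R_j)})^{-1}$. Hence $\phi|_{t=0}=0$, and at $t=0$
\[
N\sum_i\p_t\phi(y_i)+\cV_1=-\sum_{i<j\leq3}\log\Delta(e^{y_i-y_j})-(N-3)\sum_i\log\Delta(e^{y_i}).
\]
Comparing the coefficients of $N^1$ and $N^0$ gives~\eqref{eq:MMR}.
\end{proof}

Put $Y=e^y$, $\p_i=\p/\p y_i$, and
\[
x_\theta(y)=\log\frac{Y-1}{AY-A^{-1}}-\theta\phi'(y),\qquad
G_\theta(y_1,y_2)=\log(Y_1-Y_2)+\theta\phi_2(y_1,y_2).
\]
The substitution $X=e^{x_1(y)}$ is an invertible change of the formal variable over $\C((t))$.

\begin{proposition}\label{prop:F03}
After the substitution $X_i=e^{x_1(y_i)}$, the series $\Omega^f:=\p_1\p_2\p_3F^f_{0,3}$ is equal to
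\[
\p_1\p_2\p_3\Big(\cV_2+\sum_{\mathrm{cyc}}\frac{\p_1G_1(y_1,y_2)\,\p_1G_1(y_1,y_3)}{x_1'(y_1)}\Big).
\]
\end{proposition}

\begin{proof}
Let $\Pi=\prod_{i<j}(X_i-X_j)$ and
\[
\Psi_\theta=\sum_Re^{\theta\cV(\hbar l)/\hbar}s_R(p^*)\,s_R(X_1,X_2,X_3),\qquad P=\hbar\log(\Pi\Psi_\theta).
\]
Since $\Pi s_R=\det(X_i^{l_j})$ and $\cV$ is symmetric,
\begin{equation}\label{eq:flow}
\p_\theta P=e^{-P/\hbar}\,\cV(\hbar D_1,\hbar D_2,\hbar D_3)\,e^{P/\hbar}.
\end{equation}
We have $\Psi_0=\prod_i\exp(\sum_mp_m^*X_i^m/m)$. Expanding~\eqref{eq:flow} in $\theta$, we see by induction that $P=P_0+\hbar P_1+\hbar^2P_2+\cdots$ has no negative powers of $\hbar$. The coefficient of each monomial in $X,t,\hbar$ in $\log\Psi_\theta$ is a polynomial in $\theta$, so we may put $\theta=1$. There $P_2=F^f_{0,3}+\text{two-body}$, by~\eqref{eq:miwa}.

By Taylor's formula the right hand side of~\eqref{eq:flow} is
\[
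\cV+\frac\hbar2\sum\cV_{,ij}P_{,ij}+\frac{\hbar^2}6\sum\cV_{,ijk}P_{,ijk}+\frac{\hbar^2}8\sum\cV_{,ijkl}P_{,ij}P_{,kl}+O(\hbar^3).
\]
Here $P$ is differentiated by the $D_i$, and $\cV$ and its derivatives are evaluated at $(D_1P,D_2P,D_3P)$.

In order $\hbar^0$ we get $\p_\theta P_0=\sum_i\phi(D_iP_0)$. So $P_0$ is one-body. At $\theta=0$ we have $D_iP_0=\log\frac{1-X_i/A}{1-AX_i}$, and the method of characteristics shows that $y_i:=D_iP_0$ satisfies $\log X_i=x_\theta(y_i)$. We now use $y$ and $\theta$ as coordinates. Then $D_i=\p_i/x_\theta'(y_i)$, and the derivative in $\theta$ at fixed $y$ is $d/d\theta=\p_\theta-\sum_i\phi'(y_i)D_i$.

In order $\hbar^1$ we get $dP_1/d\theta=\cV_1+\text{one-body}$. At $\theta=0$ we have $P_1=\log\Pi+\text{one-body}$. Hence $P_1=\sum_{i<j}G_\theta(y_i,y_j)+\text{one-body}$.

In order $\hbar^2$ we get, modulo two-body terms,
\[
\frac{dP_2}{d\theta}\equiv\cV_2+\sum_i\Big(\frac{\p_i\cV_1\,\p_iP_1}{x_\theta'(y_i)}+\frac{\phi''(y_i)(\p_iP_1)^2}{2x_\theta'(y_i)^2}\Big)
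\equiv\cV_2+\frac d{d\theta}\sum_i\frac{(\p_iP_1)^2}{2x_\theta'(y_i)} .
\]
Modulo two-body terms the last sum is $\sum_{\mathrm{cyc}}\p_1G_\theta(y_1,y_2)\p_1G_\theta(y_1,y_3)/x_\theta'(y_1)$. At $\theta=0$ this equals
\[
\sum_{\mathrm{cyc}}\frac{Y_1(Y_1-1)(AY_1-A^{-1})}{(A-A^{-1})(Y_1-Y_2)(Y_1-Y_3)} .
\]
It is the second divided difference of a cubic polynomial, so it is one-body. The function $P_2$ is also one-body at $\theta=0$. Integration from $0$ to $1$ completes the proof.
\end{proof}

Proposition~\ref{prop:F03} exhibits $\Omega^f$ as an element of the fraction field of $\C[[t,y_1,y_2,y_3]]$. So we can take its leading term in $t$. Define the odd function
\[
\psi(y)=\frac12\coth\frac y2-\frac d{dy}\log\Delta(e^y),
\]
and for a rational function $h$ of $e^y$ put
\[
\Gamma[h]=\p_1\p_2\p_3\sum_{\mathrm{cyc}}h(y_1)\psi(y_1-y_2)\psi(y_1-y_3).
\]
By~\eqref{eq:MMR}, $x_1'=-f-t\psi'+O(t^2)$ and $\p_1G_1=\frac12+\psi(y_1-y_2)+O(t)$. The constant $\frac12$ contributes only two-body terms. We obtain the following.

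\begin{corollary}\label{cor:t0}
There is a series $\Theta$, independent of $f$, such that
\[
\Omega^f\big|_{t=0}=\Theta-f^{-1}\Gamma[1]\quad\text{for }f\neq0,\qquad
(t\,\Omega^0)\big|_{t=0}=-\Gamma[1/\psi'].
\]
\end{corollary}

\section{Failure of topological recursion}\label{sec:fail}

\begin{definition}
The function $F^f_{0,3}$ has \emph{finite rank} if it is a finite sum of products $u(X_1)v(X_2,X_3)$ of power series over some extension of $\C(A)$.
\end{definition}

This says that the matrix of coefficients, with rows $\mu_1$ and columns $(\mu_2,\mu_3)$, has finite rank. So the choice of the extension is irrelevant.

Any formula of the type~\eqref{eq:QP}, with any finite set of sequences $\xi^\eta$, implies finite rank. So does topological recursion. Indeed, it expresses $\omega_{0,3}$ as a finite sum of terms
\[
\operatorname*{Res}_{z=p}\mathcal K_p(z_1,z)\,\mathcal N_p(z,z_2,z_3),
\]
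where the points $p$ are fixed and both factors have poles of bounded order at $z=p$. Each such residue is a finite sum of products of Laurent coefficients of the two factors. This applies to any curve with finitely many ramification points, of any orders, to any kernel, and to any constant weights of the residues. In particular, it applies to the recursion proposed in~\cite{GJKS}.

\begin{theorem}\label{thm:fail}
Let $K$ be a knot with $\Delta\neq1$. Then $F^f_{0,3}$ has finite rank for at most one $f\in\C$, and it does not have finite rank for $f=0$. If $K$ is isotopic to its mirror image, then $F^f_{0,3}$ has finite rank for no $f$.
\end{theorem}

\begin{lemma}\label{lem:pole}
Let $\alpha$ be a root of $\Delta$ and let $h\neq0$. Then the rational function $\Gamma[h]$ of $Y_1,Y_2,Y_3$ has a pole along $Y_1=\alpha Y_2$.
\end{lemma}

\begin{proof}
Let $e^b=\alpha$. Only two terms of the cyclic sum are singular along $y_1-y_2=b$, and they add up to
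\[
\psi(y_1-y_2)\big(h(y_1)\psi(y_1-y_3)-h(y_2)\psi(y_2-y_3)\big).
\]
The first factor has a simple pole there. So $\Gamma[h]$ has a pole of order three, unless the $y_3$-derivative of the second factor vanishes on the divisor. In that case $h(y+b)\psi'(u+b)=h(y)\psi'(u)$ for all $y$ and $u$. Hence $\psi'(u+b)=\varkappa\,\psi'(u)$ for a constant $\varkappa$.

All poles of $\psi'$ are double. The leading coefficient is $-1$ at $e^u=1$, and at a root of $\Delta$ it is the multiplicity of the root, which is positive. Taking $u=0$ gives $\varkappa<0$. Taking $u=b$ then shows that the coefficient at $2b$ is negative, so $\alpha^2=1$. This is impossible, because $\Delta(1)=1$ and $\Delta(-1)$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
For a quotient $\Omega$ of power series in $t,y_1,y_2,y_3$, let $\operatorname{rk}\Omega$ be the rank of the infinite matrix $\big(\Omega(u_i,v_j,w_j)\big)_{i,j}$, where $u_i,v_j,w_j$ are independent variables. This rank is subadditive. If $\Omega$ is regular at $t=0$, then $\operatorname{rk}\Omega|_{t=0}\leq\operatorname{rk}\Omega$, since vanishing minors remain zero modulo $t$. If $F^f_{0,3}$ has finite rank, then $\operatorname{rk}\Omega^f<\infty$.

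Suppose that a rational function of $Y_1,Y_2,Y_3$ has rank $r<\infty$. Border a nonzero $r\times r$ minor by one row and one column. The vanishing of the resulting determinant expresses the function as a sum of products of rational functions of $Y_1$ and of $(Y_2,Y_3)$. Such a sum has no pole along $Y_1=\alpha Y_2$. By Lemma~\ref{lem:pole}, it follows that $\operatorname{rk}\Gamma[h]=\infty$ for all $h\neq0$.

Now apply Corollary~\ref{cor:t0}. Finite rank for $f=0$ would give $\operatorname{rk}\Gamma[1/\psi']<\infty$. Finite rank for two different nonzero values of $f$ would give $\operatorname{rk}\Gamma[1]<\infty$, by subtraction. Both are impossible.

Finally, taking the mirror image acts on $H_R$ by $(q,A)\mapsto(q^{-1},A^{-1})$. So if $K$ is isotopic to its mirror image, then $F^{-f}_{0,3}$ is obtained from $-F^f_{0,3}$ by the substitution $A\mapsto A^{-1}$. Finite rank for $f$ then implies finite rank for $-f$. This forces $f=0$, which is excluded.
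\end{proof}

\begin{corollary}
For a nontrivial torus knot the spectral framing is the only framing in which quasi-polynomiality holds. For the figure-eight knot neither quasi-polynomiality nor topological recursion holds in any framing.
\end{corollary}

\begin{proof}
These knots have $\Delta\neq1$. For torus knots in the spectral framing, \eqref{eq:QP} holds by~\cite{DPSS}. The figure-eight knot is isotopic to its mirror image.
\end{proof}

\begin{remark}
A meromorphic function on $\Sigma^3$ whose poles lie on divisors $z_i=\mathrm{const}$ is a finite sum of products. So in all integer framings excluded by Theorem~\ref{thm:fail}, the differential $\omega_{0,3}$ does have poles on the divisors $\tau(z_i,z_j)=0$. These divisors therefore cannot be omitted from Theorem~\ref{thm:main}.
\end{remark}

\begin{remark}
We do not classify the knots for which topological recursion holds. Theorem~\ref{thm:fail} says nothing about knots with $\Delta=1$, and it leaves one possible framing for a chiral knot. We also do not claim that the map in Proposition~\ref{prop:aug} is birational onto its image, or that its image is the whole augmentation curve.
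\end{remark}

\end{document}
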